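# Volume-preserving mean curvature flow through singularities: regularity and weak-strong uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that volume-preserving mean curvature flow has a unique continuation through spherical and cylindrical singularities, in every dimension. First, we introduce a class of Brakke-type solutions, show that they exist globally, and prove a local regularity theorem which requires only that the Lagrange multiplier be square integrable. Secondly, we show that, as long as one such solution has only spherical and cylindrical singularities, it is the only Brakke solution and the only viscosity solution with its initial datum. Finally, we prove that De Giorgi-type varifold solutions do not share this property: in three dimensions a continuum of them branches off at a neckpinch.

## 1. Introduction

Let $d\ge2$, $n=d-1$, and let $\Omega=\mathbb T^d$ be the flat torus. A family of smooth open sets $\mathscr A(t)\subset\Omega$ moves by volume-preserving mean curvature flow if the velocity of its boundary is
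$$\mathbf V=\mathbf H-\lambda\mathbf n,\qquad \lambda(t)=\frac1{\mathcal H^{n}(\partial\mathscr A(t))}\int_{\partial\mathscr A(t)}\mathbf H\cdot\mathbf n\,d\mathcal H^{n},\tag{1.1}$$
where $\mathbf H$ is the mean curvature vector and $\mathbf n$ the inner unit normal. Smooth solutions exist for a short time [ES], and for all times if $\mathscr A(0)$ is convex [Ga, Hu]. In general, components shrink to points, necks pinch off, and sheets collide [MS].

Weak solutions are designed to continue the flow past these events. They have been constructed by minimizing movements [MSS], by viscosity methods for star-shaped sets [KK], and as limits of a nonlocal Allen–Cahn equation by Takasao [Ta]. Chiesa and Takasao [CT] derived a Brakke-type inequality for these limits. Poiatti [Po] showed that they are De Giorgi-type varifold solutions, extending the notion of Hensel and Laux [HL]. Agreement with the classical solution was proved by Julin and Niinikoski [JN] for minimizing movements, by Laux [La] for distributional solutions, and in [Po] for varifold solutions. All these uniqueness results end at the first singular time. They leave open whether (1.1) determines the evolution afterwards.

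For ordinary mean curvature flow, uniqueness through cylindrical singularities follows from the work of Hershkovits and White [HW] and from the mean convex neighborhood theorems [CHH, CHHW, BL]. That argument compares the flow with its own time translates. It is not available for (1.1), which has no comparison principle. A singularity changes $\lambda$, and thereby the motion of the whole interface, including every other singularity. Moreover, $\lambda$ is only known to lie in $L^2$. This class is scale invariant and lies just outside the regularity theory of Kasai and Tonegawa [KT]. Related results are the eventual regularity of minimizing movements for $d\le3$ [AJJ] and the stability of planar multiphase flow past shrinking circles [FHMM].

Our first result, Theorem 3.4, is a local regularity theorem for Brakke-type solutions with $\lambda\in L^2$. Its proof follows the viscosity approach to improvement of flatness of [Sa, DGS].

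Our second and main result, Theorem 3.7, is weak-strong uniqueness through singularities. The "strong" solution may have any number of singularities, isolated or not, provided its tangent flows are multiplicity-one spheres or cylinders. No further assumption is made on $\lambda$.

The proof goes as follows. As in [LS], we compare two multipliers through the primitive $\Lambda$ of their difference. If the two interfaces are a distance $\Lambda+z$ apart, then to first order
$$\partial_tz=\Delta z+|A|^2(z+\Lambda).$$
Let $\rho$ be the regularity scale. We prove a nonlinear form of the estimate $|z|\le\rho^{-\beta}\|\Lambda\|_{L^2}$, for every $\beta>1$. The use of a curvature weight and of a vanishing theorem on the singularity models is inspired by the work of Bamler and Kleiner on Ricci flow [BK]. The volume constraint then gives $|\Lambda(t)|\le N(t)\|\Lambda\|_{L^2(0,t)}$, where $N(t)$ is roughly the integral of $\rho^{-\beta}$ over the interface. A hole-filling argument shows that $N\in L^2$ for some $\beta>1$, and Gronwall's lemma concludes.

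Our third result, Theorem 3.9, shows that the solution concept of [HL, Po] cannot give such a theorem. At a neckpinch in dimension three, De Giorgi-type varifold solutions lose uniqueness immediately, although the Brakke solution stays unique.

Collisions of two sheets have tangent flows of multiplicity two and are not covered. For cylinders whose axis has dimension at least two, which occur only for $d\ge4$, we rely on the preprint [BL]. Bounded flows in $\mathbb R^d$ are included, by placing them in a large torus.

**Structure of the paper.** Section 2 fixes notation and states the results we quote. Section 3 presents the main results. Section 4 collects consequences of the monotonicity formula, and Section 5 proves the regularity theorem. Section 6 describes the flow near cylindrical singularities. Uniqueness is proved in Section 7 and non-uniqueness in Section 8. Appendix A contains the existence proof.

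## 2. Preliminaries

1. **Space-time.** We write $X=(x,t)$ and $|X|=\max\{|x|,|t|^{1/2}\}$. The open balls of this metric are $Q_r(X)$. The backward heat kernel is
$$\Phi_X(y,\tau)=(4\pi(t-\tau))^{-n/2}e^{-|x-y|^2/4(t-\tau)}.$$
The time slices of a space-time set $Z$ are $Z_t$, and $|Z_t|$ is their Lebesgue measure. Functions in $C^{2,1}$ have two continuous space derivatives and one continuous time derivative. Where $\nabla\varphi\neq0$ we set $\Delta^\top\varphi=(I-e\otimes e):\nabla^2\varphi$ with $e=\nabla\varphi/|\nabla\varphi|$.

2. **Brakke flows.** We refer to [Br, Il]. An integral Brakke flow is *unit-regular* if it is smooth in a space-time neighborhood of each point of Gaussian density one. It is *cyclic* if for a.e. time its associated flat chain mod 2 has no boundary. If integral varifolds whose chains have no boundary converge with locally bounded first variation, then their chains converge to the chain of the limit [W2].

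3. **Cylinders.** A *plane* is a static hyperplane of multiplicity one. A *cylinder* is a rotation of the multiplicity-one flow $\mathbb S^j(\sqrt{-2jt})\times\mathbb R^{n-j}$, $t<0$, with $1\le j\le n$. In particular, spheres count as cylinders. Among self-similarly shrinking integral Brakke flows with a given bound on the area ratios, any flow weakly close enough to a plane or a cylinder is a rotation of it ([Br], [CIM]). We refer to this as *isolation*.

4. **Model flows.** We use the following classification.

**Theorem 2.1** ([CHH, CHHW] for $j=n-1$, [BL] for $j<n-1$). *An ancient, unit-regular, cyclic, integral Brakke flow in $\mathbb R^d$ which has a cylinder as a tangent flow at $-\infty$ is either the product of a compact convex flow with some $\mathbb R^l$, $l\ge0$, or a convex translating soliton with positive mean curvature.*

For $j=n$ this follows from Brakke's regularity theorem and the preservation of convexity. We call these flows *model flows*.

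Before its extinction time $T^*\le\infty$, a model flow is smooth and connected, with $H>0$. All its points at time $T^*$ are singular, with cylinders as tangent flows. Its support function is concave in $t$, and $H$ is bounded on $(-\infty,t]$ for $t<T^*$. These two facts are clear for translators and follow from the Harnack inequality [Ha] otherwise. Since the flow is asymptotic to a cylinder, $\inf H=0$ on $(-\infty,t]$ and the flow sweeps out $\mathbb R^d$. Its support is thus the graph $\{t=U(x)\}$ of a continuous function, with $|\nabla U|=1/H$ at regular points.

## 3. Main results on the flow through singularities

### 3.1. Definition, existence and regularity

Fix an open set $\mathscr A_0\subset\Omega$ with smooth nonempty boundary.

**Definition 3.1** (Brakke solution). A triple $\mathcal F=(\omega,\chi,\lambda)$ is a *Brakke solution* of (1.1) on $[0,T_1)$ if the following holds.

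- (Phase) $\chi\in C([0,T_1);L^1(\Omega;\{0,1\}))$. The Radon measures $\omega_t$ are left-continuous in $t$, and $\nabla\chi_t=\mathbf m\,\omega_t$ with $|\mathbf m|\le1$.
- (Integrality and parity) For a.e. $t$, $\omega_t$ is the mass of an integral $n$-varifold with generalized mean curvature $\mathbf H\in L^2_{loc}(d\omega_t\,dt)$. Up to a null set, its multiplicity is odd exactly on the reduced boundary of $\{\chi_t=1\}$.
- (Local energy inequality) $\lambda\in L^2_{loc}([0,T_1))$, and there is a left-continuous function $\kappa$, with $\kappa(t)-\frac14\int_0^t\lambda^2$ nondecreasing, such that for all $t_1<t_2$ and all nonnegative $\phi\in C^1_c$,
$$\Big[e^{-\kappa}\!\int\phi\,d\omega_t\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!e^{-\kappa}\!\int\Big(-\phi\big|\mathbf H-\tfrac\lambda2\mathbf m\big|^2+\nabla\phi\cdot(\mathbf H-\lambda\mathbf m)+\partial_t\phi\Big)d\omega_t\,dt.\tag{3.1}$$
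- (Global conditions) $\chi_0=\chi_{\mathscr A_0}$, $\omega_0=|\nabla\chi_0|$, $\int\chi_t\,dx=|\mathscr A_0|$, and $\omega_t(\Omega)$ is nonincreasing.

**Remark 3.2.** Brakke's usual inequality for the velocity $\mathbf H-\lambda\mathbf m$ implies (3.1) with $\kappa=\frac14\int_0^t\lambda^2$. In particular, classical solutions are Brakke solutions. Allowing a larger $\kappa$ makes (3.1) stable under weak convergence of the multipliers.

**Theorem 3.3** (Existence). *Every sharp interface limit of the nonlocal Allen–Cahn equation of [Ta], with data well-prepared for $\mathscr A_0$ as in [Po, Definition 4.3], is a Brakke solution on $[0,\infty)$ after modification on a null set of times.*

A *forced flow* is a triple on $\mathbb R^d\times I$, with $I$ an interval, which satisfies the first three items of Definition 3.1 and the bound $\omega_t(B_r(x))\le D_0r^n(1+r)$. By Lemma 4.1(a), the periodic lift of a Brakke solution is a forced flow on compact time intervals. We write $\mathcal F_{X,R}$ for the parabolic rescaling which maps $Q_R(X)$ to $Q_1$. It leaves $\int\lambda^2dt$ and the oscillation of $\kappa$ unchanged.

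Let $\mathcal M$ be the closure of $\bigcup_t\operatorname{supp}\omega_t\times\{t\}$, with slices $M_t$. Off $\mathcal M$, the phase $\chi$ is locally constant in space-time. We set
$$K^+=\mathcal M\cup\{\chi=1\},\qquad K^-=\mathcal M\cup\{\chi=0\},\qquad S=s+L,$$
where $s(\cdot,t)$ is the signed distance to $M_t$, negative where $\chi=1$, and $L$ is a primitive of $\lambda$. The outer normal is $\nu=-\mathbf n$.

A point of $\mathcal M$ is *regular* if, in a neighborhood of it, $\omega_t=|\nabla\chi_t|$ for a.e. $t$, $S\in C^{2,1}$, and
$$\partial_tS(x,t)=\Delta s(\pi(x,t),t),\tag{3.2}$$
where $\pi$ is the nearest point projection onto $M_t$. Equation (3.2) is the law $\mathbf V=\mathbf H-\lambda\mathbf n$. The other points of $\mathcal M$ with $t>0$ are *singular*.

**Theorem 3.4** (Local regularity). *There are $\varepsilon_0,r_0,C>0$, depending on $d$ and $D_0$, with the following property. Let a forced flow on $[-1,1]$ satisfy*
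$$0\in\mathcal M,\qquad\kappa(1)-\kappa(-1)\le\varepsilon_0,\qquad\int\Phi_0\,d\omega_{-1}\le1+\varepsilon_0.$$
*Then all points of $\mathcal M\cap Q_{r_0}$ are regular, $S\in C^{2,1}(Q_{r_0})$ satisfies (3.2), and $\|s(\cdot,t)\|_{C^{2,1/4}(B_{r_0})}\le C$ for $|t|<r_0^2$.*

### 3.2. Weak-strong uniqueness and its failure for De Giorgi solutions

We also allow competitors which carry no varifold and may have interior. The time dependence is treated as in [Is].

**Definition 3.5** (Viscosity solution). A closed space-time set $Z$ is a *subflow with forcing* $\tilde\lambda\in L^2_{loc}$ if the following two conditions hold.

- (V0) On compact time intervals, $\operatorname{dist}(x,Z_\tau)\le C\sqrt{t-\tau}$ for all $(x,t)\in Z$ and $\tau<t$.
- (V1) Let $X_0=(x_0,t_0)\in Z$, with $t_0$ not the initial time. Let $\varphi\in C^{2,1}$ and $g=g(t)\in W^{1,1}$ satisfy $\nabla\varphi\ne0$ and $g'+\tilde\lambda|\nabla\varphi|\le0$ near $X_0$. If $\varphi+g$ has a local maximum on $Z\cap\{t\le t_0\}$ at $X_0$, then $\partial_t\varphi\ge\Delta^\top\varphi$ at $X_0$.

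A *viscosity solution* of (1.1) is a pair of subflows $Z^\pm$ with forcings $\pm\tilde\lambda$ such that
$$Z_0^+\subset\overline{\mathscr A_0},\qquad Z_0^-\subset\Omega\setminus\mathscr A_0,\qquad |Z_t^+|\ge|\mathscr A_0|,\qquad|Z_t^-|\ge|\Omega\setminus\mathscr A_0|.\tag{3.3}$$

**Definition 3.6** (Tame times). A time $t>0$ is *tame* for a Brakke solution if, at every point of $M_t\times\{t\}$, every tangent flow is a plane or a cylinder for negative times. We let $T_{\rm tame}$ be the supremum of those $T$ for which all times in $(0,T)$ are tame.

Tameness of $t$ depends only on the flow before $t$.

**Theorem 3.7** (Weak-strong uniqueness through singularities). *Let $(\omega,\chi,\lambda)$ be a Brakke solution. Then $T_{\rm tame}>0$ and the set of tame times is open. On $[0,T_{\rm tame})$ the following holds.*

1. *$\omega_t=|\nabla\chi_t|$, and $K^\pm$ is a viscosity solution.*
2. *Every Brakke solution starting from $\mathscr A_0$ coincides with $(\omega,\chi,\lambda)$.*
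3. *Every viscosity solution starting from $\mathscr A_0$ satisfies $\tilde\lambda=\lambda$ a.e., $Z^\pm\subset K^\pm$ and $|K_t^\pm\setminus Z_t^\pm|=0$.*

Theorems 3.3 and 3.7 have the following immediate consequence.

**Corollary 3.8.** *Suppose that at the first singular time $T$ of a classical solution all tangent flows are planes or cylinders. Then the solution has a unique continuation to an interval $[0,T_{\rm tame})$ with $T_{\rm tame}>T$. Either $T_{\rm tame}=\infty$, or a tangent flow of another kind occurs at $T_{\rm tame}$. On this interval the whole family of Allen–Cahn approximations converges, and their time-integrated energies converge to the time-integrated perimeter.*

We recall from [Po, Definition 3.1] that a *De Giorgi-type varifold solution* consists of a phase $\chi$ of constant volume, a function $\lambda\in L^2_{loc}$, and oriented varifolds $\mu_t=\omega_t\otimes\pi_{x,t}$ on $\Omega\times\mathbb S^{n}$ with square integrable mean curvature. One requires $\nabla\chi_t=\mathbf m\,\omega_t$ with $\mathbf m=\int p\,d\pi_{x,t}$, the equation $\partial_t\chi+V\omega_t=0$ for some $V\in L^2(d\omega_t\,dt)$, and
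$$\omega_{t_2}(\Omega)+\frac12\int_{t_1}^{t_2}\!\!\int\big(V^2+|\mathbf H-\lambda\mathbf m|^2\big)d\omega_t\,dt\le\omega_{t_1}(\Omega)\tag{3.4}$$
for $t_1=0$ and a.e. $t_2$. By [Po, Theorem 3.5], the limits in Theorem 3.3 are such solutions, and they satisfy (3.4) also for a.e. $t_1<t_2$.

**Theorem 3.9** (Non-uniqueness of De Giorgi solutions). *Let $d=3$, and consider a solution given by Theorem 3.3. Suppose that for some $T<T_{\rm tame}$ a connected component of $M_T$ contains both regular and singular points. Then for every $\delta>0$ there is a continuum of De Giorgi-type varifold solutions which agree with it on $[0,T]$ and whose phases are pairwise different on $[0,T+\delta]$. They satisfy (3.4) also for a.e. $t_1<t_2$.*

These varifolds are not rectifiable. The definition in [Po] allows this: Allard's rectifiability theorem, invoked in [Po, Remark 3.2], would require positive density.

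**Proposition 3.10.** *There are smooth sets $\mathscr A_0\subset\mathbb T^3$ for which the hypotheses of Corollary 3.8 and Theorem 3.9 hold at the first singular time.*

## 4. Monotonicity and compactness

Constants may depend on $d$, $D_0$ and the oscillation of $\kappa$. By approximation, (3.1) holds for Gaussians, and for test functions which are only absolutely continuous in time.

**Lemma 4.1.** *Let $X=(x,t)$. A forced flow has the following properties.*

- (a) *The function $\tau\mapsto e^{-\kappa(\tau)}\int\Phi_X\,d\omega_\tau$ is nonincreasing for $\tau<t$.*
- (b) *If $X\in\mathcal M$ and $0<t-\tau\le1$, then $\int\Phi_X\,d\omega_\tau\ge e^{\kappa(\tau)-\kappa(t+)}$ and $\omega_\tau(B_{C\sqrt{t-\tau}}(x))\ge c(t-\tau)^{n/2}$.*
- (c) *$\iint_{Q_r(X)}|\mathbf H|^2d\omega_\tau\,d\tau\le Cr^n$ for $r\le1$.*

*Proof.* The vector $\mathbf m$ is normal to the varifold a.e., and so is $\mathbf H$ by [Br, 5.8]. Take $\phi=\Phi_X$ in (3.1) and add the identity $\int(\operatorname{div}_M\nabla\Phi_X+\nabla\Phi_X\cdot\mathbf H)\,d\omega_\tau=0$. As in Huisken's computation, the integrand becomes
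$$-\Phi_X\big|\mathbf H-\tfrac\lambda2\mathbf m-\nabla^\perp\log\Phi_X\big|^2.$$
This proves (a), without using the area bound in the periodic case.

Points $(y,t')$ at which $\omega_{t'}$ has a tangent plane of integer multiplicity are dense in $\mathcal M$ at noninitial times. At such a point $\lim_{h\downarrow0}\int\Phi_{(y,t'+h)}d\omega_{t'}\ge1$. Now (a) gives the first part of (b), and the area bound controls the Gaussian tail and gives the second. For (c), take for $\phi$ the square of a cutoff function and use Young's inequality. ∎

**Lemma 4.2.** *Let $\mathcal F_k$ be forced flows with the same $D_0$, such that the oscillation of $\kappa_k$ tends to zero on compact intervals. A subsequence converges to a cyclic integral Brakke flow, and the supports converge locally in Hausdorff distance. Off the limit support the phases converge, and they differ on the two sides of any smooth piece of multiplicity one.*

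*Proof.* By Lemma 4.1(c), the terms containing $\lambda_k$ in (3.1) tend to zero. So the proof of [Il, 7.1] applies. For a.e. $t$ it gives a subsequence of varifolds converging with locally bounded first variation, and parity passes to the limit by [W2]. The supports converge by Lemma 4.1(b). ∎

Convergence of forced flows always refers to this situation.

## 5. Proof of Theorem 3.4

We say that the flow is *$\varepsilon$-flat at $(Y,r)$*, where $Y=(y,\tau)\in\mathcal M$, if there is a unit vector $e=e(Y,r)$ such that, in $Q_r(Y)$, the set $\mathcal M$ lies in the slab $\{|(x-y)\cdot e|\le\varepsilon r\}$, with $\chi=1$ below the slab and $\chi=0$ above it. The directions of nested cylinders of comparable size differ by at most $C\varepsilon$.

### 5.1. Flatness at all scales

Fix $\varepsilon>0$. By Lemma 4.1(a) and the area bound, there is $r_1=r_1(\varepsilon_0)$ such that all Gaussian integrals centered in $Q_{r_1}$ are at most $1+4\varepsilon_0$. We claim that, if $\varepsilon_0$ and $r_2/r_1$ are small, the flow is $\varepsilon$-flat at $(Y,r)$ for all $Y\in\mathcal M\cap Q_{r_2}$ and $r\le r_2$.

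Otherwise a sequence of rescalings converges to an ancient flow which contains the origin and has all Gaussian integrals at most one. By equality in the monotonicity formula, this flow is a plane for $t<0$. Its support stays in that plane afterwards. Lemma 4.2 then gives flatness, a contradiction.

In $Q_{r_2}$ the multiplicity is less than two. By flatness, $M_t$ lies in the essential boundary of $\{\chi_t=1\}$ there. Hence $\omega_t=|\nabla\chi_t|$ in $Q_{r_2}$ for a.e. $t$.

### 5.2. The viscosity inequalities

**Lemma 5.1.** *Let $\varepsilon$ be small. Suppose that near $X_0\in\mathcal M$ the flow is $\varepsilon$-flat at all points and all small scales, and that $\omega_t=|\nabla\chi_t|$ there for a.e. $t$. Then $K^\pm$ satisfies (V1) at $X_0$ with forcing $\pm\lambda$.*

*Proof.* By symmetry we consider $K^+$. Let $X_0=0$, let $\varphi,g$ be as in (V1) with $(\varphi+g)(0)=0$, and suppose $\partial_t\varphi<\Delta^\top\varphi$ at $0$.

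For small $\varrho$ we work in $B_\varrho\times[-\varrho^2,0]$. Replace $\varphi$ by $\varphi-|x|^4-t^2$ and $g$ by $g+4\varrho^3\int_t^0|\lambda|$. Both differential inequalities then hold on this cylinder. The term added to $g$ is $o(\varrho^4)$. Thus, on $\mathcal M$, the function
$$q=(\varphi+g+\varrho^4/4)_+$$
vanishes for $|x|\ge3\varrho/4$ and near $t=-\varrho^2$, while $q(0)>0$.

Put $e=\nabla\varphi/|\nabla\varphi|$ and $b^2=1-(\nu\cdot e)^2$. Take $\phi=q^4$ in (3.1), drop the square, and integrate $\nabla\phi\cdot\mathbf H$ by parts. The integrand becomes
$$-12q^2|\nabla\varphi|^2b^2+4q^3\big(\partial_t\varphi-\operatorname{div}_M\nabla\varphi+g'+\lambda\nabla\varphi\cdot\nu\big)\le-cq^2b^2+C(1+|\lambda|)q^3|\nu-e|.$$
We claim that for a.e. $t$
$$\int q^2|\nu-e|^2d\omega_t\le C\int q^2b^2d\omega_t.\tag{5.1}$$
Given (5.1), the inequalities of Young and Gronwall yield $\int q^4d\omega_t=0$ for $t\le0$, since $\lambda^2\in L^1$. This contradicts Lemma 4.1(b).

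Where $\nu\cdot e\ge0$ we have $|\nu-e|^2\le2b^2$. So consider a point $y$ of the reduced boundary with $q>0$ and $\nu\cdot e<0$, and put $Y=(y,t)$ and $e_0=e(0)$. For small $\varrho$ we have $|e-e_0|\le\varepsilon$ on the cylinder.

The touching condition gives $|e(0,2\varrho)-e_0|\le C\varepsilon$, and hence $|e(Y,\varrho/8)-e_0|\le C\varepsilon$. For small $r$, on the other hand, $|e(Y,r)-\nu(y)|\le C\varepsilon$. So there is $r\le\varrho/8$ with $|e(Y,r)\cdot e_0|\le C\varepsilon$.

Let $B'=B_{r/4}(y+\frac r2e_0)$. On $B'$ we have $q\ge c\sup_{B_r(y)}q$. The slab passes within $C\varepsilon r$ of the center of $B'$ and separates the phases, so $\int_{B'}|\nu\cdot e(Y,r)|\,d\omega_t\ge cr^n$. Since $|\nu\cdot e(Y,r)|\le b+C\varepsilon$, the area bound gives $\int_{B'}b^2d\omega_t\ge cr^n$. Therefore
$$\int_{B_r(y)}q^2d\omega_t\le C\int_{B_r(y)}q^2b^2d\omega_t,$$
and (5.1) follows from Besicovitch's covering theorem. ∎

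### 5.3. Improvement of flatness

Rescale so that $r_2=4$, and assume $\int\lambda^2\le\varepsilon^2$. Call a polynomial *admissible at* $Y=(y,\tau)$ if it has the form
$$P=c+e\cdot(x-y)+\tfrac12A(x-y)\cdot(x-y)+(t-\tau)\operatorname{tr}A,\qquad|e|=1,\quad A=A^T,\quad Ae=0.$$
Then $|\nabla P|^2=1+|A(x-y)|^2$. For $Y\in\mathcal M$ let
$$\vartheta(Y,r)=\inf_P\Big\{r^{-1}\|S-P\|_{L^\infty(Q_r(Y))}+(r|A|)^{3/2}\Big\}.$$
Flatness gives $\vartheta(Y,r)\le C_1\varepsilon$ for $Y\in Q_3$ and $r\le1$.

**Lemma 5.2.** *There are $\eta\in(0,\frac18)$ and $\varepsilon>0$ with the following property. Let $Y\in\mathcal M\cap Q_2$, $r\le 1$ and $0<\delta\le C_1\varepsilon$. If $\vartheta(Y',r')\le\delta$ for all $Y'\in\mathcal M\cap Q_r(Y)$ and $r'\le r$, then $\vartheta(Y,\eta r)\le\eta^{5/4}\delta$.*

*Proof.* Take a sequence of flows satisfying the hypothesis with $Y=0$, $r=1$ and $\varepsilon_k,\delta_k\to0$. Choose almost optimal polynomials $P_k$, rotated so that $e=e_d$. Then $|A_k|\le(2\delta_k)^{2/3}$, and $v_k=(S_k-P_k)/\delta_k$ satisfies $|v_k|\le2$ on $Q_1$.

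For $Y'\in\mathcal M_k\cap Q_{1/2}$ and $r'\le\frac12$, the function $v_k$ is within $2r'$ of a polynomial of parabolic degree two on $Q_{r'}(Y')$. Comparing these polynomials on dyadic scales gives $\operatorname{osc}_{Q_{r'}(Y')}v_k\le Cr'|\log r'|$. So, along a subsequence, $v_k|_{\mathcal M_k}$ converges uniformly to a continuous function $v(x',t)$ on $Q_{1/2}\cap\{x_d=0\}$.

We show that $v$ is caloric. Let $\zeta(x',t)$ be smooth and let $\zeta-v$ have a strict local maximum. Set
$$\varphi=P_k+\delta_k\zeta,\qquad g=-L_k-\delta_k\int_0^t|\lambda_k|.$$
Since $|\nabla\varphi|=1+O(\delta_k^{4/3})$, we have $g'+\lambda_k|\nabla\varphi|\le0$. On $\mathcal M_k$ we have $S_k=L_k$, and so $\varphi+g=\delta_k(\zeta-v_k+o(1))$. As $\varphi$ increases in $x_d$, the function $\varphi+g$ has a local maximum on $K_k^+$ at a nearby point of $\mathcal M_k$. Lemma 5.1 gives $\delta_k(\partial_t\zeta-\Delta\zeta)\ge-C\delta_k^2$ there. Thus $v$ is a viscosity supersolution of the heat equation. Using $K_k^-$, it is also a subsolution.

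Let $p$ be the Taylor polynomial of $v$ at $0$ of parabolic degree two. Then $P_k+\delta_kp$ differs by $O(\delta_k^{5/3})$ from an admissible polynomial $P_k'$ with $|A_k'|\le C\delta_k^{2/3}$. On $\mathcal M_k\cap Q_{3\eta}$ we obtain
$$|P_k'-L_k|\le(C\eta^3+o(1))\delta_k.$$
Now $|\nabla P_k'|=1+O(\delta_k^{4/3})$, and the phases lie on opposite sides of this strip. Following gradient lines of $P_k'$, we see that $P_k'-L_k$ equals the signed distance $s_k$ on $Q_\eta$ up to an error $(C\eta^3+o(1))\delta_k$. Hence
$$\vartheta(0,\eta)\le(C\eta^2+C\eta^{3/2}+o(1))\delta_k.$$
This proves the lemma once $\eta$ is fixed small enough. ∎

Iterating Lemma 5.2 gives $\vartheta(Y,r)\le C\varepsilon r^{5/4}$ for $Y\in\mathcal M\cap Q_{1/2}$. So there are admissible polynomials $P_Y$ with $|A_Y|\le C\varepsilon$ and
$$|S-P_Y|\le C\varepsilon r^{9/4}\quad\text{on }Q_r(Y).\tag{5.2}$$
By Whitney's extension theorem, $M_t$ is locally contained in a $C^{2,1/4}$ hypersurface. It equals that hypersurface because it separates the phases. This gives the bound on $s(\cdot,t)$, and by interpolation $\nabla s$ and $\nabla^2s$ are continuous in time.

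It remains to prove (3.2). Let $x=y+\sigma e$ with $e=\nabla s(y,\tau)$, and put $e'=\nabla s(y,\tau+h)$. By (5.2) and interpolation, $|e-e'|\le C|h|^{5/8}$. At time $\tau+h$ the gradient of $s$ equals $e'$ along the segment from $y$ to $y+\sigma e'$. Thus
$$s(x,\tau+h)=s(y,\tau+h)+\sigma+O(|e-e'|^2).$$
With (5.2) this gives $\partial_tS(x,\tau)=\operatorname{tr}A_Y=\Delta s(y,\tau)$. Theorem 3.4 is proved. ∎

Applying the theorem along a convergent sequence, we obtain the following.

**Corollary 5.3.** *The limits in Lemma 4.2 are unit-regular. Near their points of density one, $\mathcal F_k$ is regular for large $k$, and $s_k$ converges uniformly together with two space derivatives.*

## 6. The flow near a tame time

### 6.1. Removing the jump of $\kappa$

**Lemma 6.1.** *Let $t_0=0$ or let $t_0$ be tame. Then $\omega_{t_0}=|\nabla\chi_{t_0}|$, and $\kappa$ can be chosen continuous at $t_0$. If $t_0$ is tame, then $\mathcal H^n$-a.e. point of $M_{t_0}$ is regular.*

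*Proof.* Let $t_0$ be tame. Since $\kappa$ is left-continuous, Lemma 4.2 applies to blow-ups restricted to negative times. The Gaussian density at a point determines whether its tangent flows are planes or cylinders.

At a cylindrical point $x$, Lemma 4.1(b) shows that for each $\varepsilon$ and all small $r$, the set $M_{t_0}\cap B_r(x)$ lies within $\varepsilon r$ of an $(n-1)$-plane. It is therefore covered by $C\varepsilon^{1-n}$ balls of radius $\varepsilon r$. Iterating this covering shows that the cylindrical points form an $\mathcal H^n$-null set. By the area bound, this set is also $\omega_{t_0}$-null.

At a planar point, (3.1) shows that blow-ups of $\omega_{t_0}$ are bounded by the area measure of the limit plane. By Lemmas 4.1(b) and 4.2, the corresponding blow-ups of $\chi_{t_0}$ are half-spaces. Thus
$$\liminf_{r\to0}\frac{|\nabla\chi_{t_0}|(B_r(x))}{\omega_{t_0}(B_r(x))}\ge1,$$
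and differentiation of measures gives $\omega_{t_0}=|\nabla\chi_{t_0}|$. For $t_0=0$ this identity is part of the definition.

Every limit point of $\omega_t$ as $t\downarrow t_0$ dominates $|\nabla\chi_{t_0}|$ and has mass at most $\omega_{t_0}(\Omega)$. So $\omega_t$ is continuous at $t_0$, and (3.1) remains true if we subtract the jump of $\kappa$ for $t>t_0$. Planar points are now regular by Theorem 3.4. ∎

### 6.2. Limit flows

The next argument adapts the proof of the canonical neighborhood theorem in [CHH, CHHW].

**Proposition 6.2.** *Let $\mathcal F_k$ converge to a flow which is a plane or a cylinder for $t<0$. Let $0\in\mathcal M_k$ and $R_k\to0$. Then every limit of $(\mathcal F_k)_{0,R_k}$ is a plane or a model flow.*

*Proof.* For a plane this follows from Theorem 3.4. For cylinders we argue by induction on the Gaussian density, which takes finitely many values.

Metrize the weak convergence of the measures $\omega_t\,dt$ on $\{t<0\}$. Let $\varepsilon$ be small enough for isolation to hold. Let $r_k\ge R_k$ be minimal such that, for all $r\in[r_k,1]$, the flow $(\mathcal F_k)_{0,r}$ is within $\varepsilon$ of a rotation of the given cylinder. Then $r_k\to0$.

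Let $\mathcal G$ be a limit of $(\mathcal F_k)_{0,r_k}$. Its tangent flows at $-\infty$ are within $\varepsilon$ of such rotations, so they are cylinders. By Corollary 5.3 and Theorem 2.1, $\mathcal G$ is a model flow. If $r_k/R_k$ is bounded, we are done.

Otherwise $\mathcal G$ has distance exactly $\varepsilon$ from the rotations of the cylinder. It is then not self-similar about the origin, so its density there is strictly smaller than its density at $-\infty$. Its tangent flow at the origin is thus a plane or a cylinder of smaller density. Choose scales $R_k\ll r_k'\ll r_k$ along which $(\mathcal F_k)_{0,r_k'}$ converges to this tangent flow, and apply the induction hypothesis. ∎

For the rest of this section, fix a tame time $t_0$, with $\kappa$ continuous at $t_0$. Let $\mathfrak M$ be the set of limits of $\mathcal F_{X_k,R_k}$, where $R_k\to0$ and the times of $X_k$ tend to $t_0$. This set is compact and invariant under translations and dilations.

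**Lemma 6.3.** *Every nonempty flow in $\mathfrak M$ is a plane or a model flow. All times near $t_0$ are tame.*

*Proof.* We may assume that $X_k\in\mathcal M$ and $X_k\to X$. Choose $r_k\to0$ with $r_k\gg R_k+|X_k-X|$, and apply Proposition 6.2 to $\mathcal F_{X_k,r_k}$.

Next, take tangent flows at points whose times tend to $t_0$. A subsequence converges, for $t<0$, to a self-similar element of $\mathfrak M$, which must be a plane or a cylinder. By isolation, the tangent flows of this subsequence are eventually planes or cylinders. ∎

### 6.3. The regularity scale

Fix a small $\rho_*\in(0,1)$. For any space-time point $X$, let $\rho(X)$ be the supremum of those $r\le\rho_*$ for which all points of $\mathcal M\cap Q_r(X)$ are regular, with second fundamental form $|A|\le1/r$. The function $\rho$ is 1-Lipschitz and vanishes exactly at the singular points.

For flows in $\mathfrak M$ we define $\rho$ without the restriction $r\le\rho_*$, so that it is finite exactly for model flows. The regularity scales converge along blow-up sequences and along sequences in $\mathfrak M$. This follows from Corollary 5.3 and from the fact that a model flow has unbounded curvature near its singular points.

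By compactness, there is $C$ such that the model flows in $\mathfrak M$ satisfy
$$C^{-1}\le\rho H\le C\ \text{ at regular points},\qquad|t-U(x)|\le C\rho\min\{\rho,|s|\}\ \text{ everywhere}.\tag{6.1}$$
To see the second bound, scale so that $\rho(X)=1$. There is $Y=(y,U(y))$ with $|X-Y|\le1$. The first bound gives
$$|\nabla U(x')|\le C\big(2+|x'-y|+|U(x')-U(y)|^{1/2}\big).$$
Hence $|\nabla U|\le C$ on $B_3(y)$, which proves the claim.

**Proposition 6.4.** *Let $w(R,t)=|\{x:\rho(x,t)\le R\}|$. There are $\gamma,\delta,C>0$ such that, for all $R>0$,*
$$\sup_{|t-t_0|\le\delta}w(R,t)\le CR,\qquad\int_{t_0-\delta}^{t_0+\delta}w(R,t)\,dt\le CR^{3+\gamma}.$$

*Proof.* It suffices to consider small $R$. If $\rho(x,t)\le R$, then $\overline{Q_R(x,t)}$ meets $\mathcal M$. So $\omega_{t-2R^2}(B_{CR}(x))\ge cR^n$ by Lemma 4.1(b), and a packing argument gives the first bound.

For the second, we claim that there are $\delta,R_0,C_2$ such that the following holds at times within $2\delta$ of $t_0$.

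- (i) At regular points with $\rho\le R_0$ we have $|\mathbf H|\ge1/(C_2\rho)$.
- (ii) If $\rho(X)\le R\le R_0$, then the set $Q_{C_2R}(X)\cap\{R<\rho<4R\}$ has $\omega_t\,dt$-measure at least $R^{n+2}/C_2$.

If (i) failed, blowing up would give a model flow with a regular point where $H=0$. If (ii) failed, we would get a model flow with $\rho(0)\le1$ and no mass in $\{1<\rho<4\}$. But on its connected support $\rho$ is continuous, unbounded, and somewhere at most $2$. This proves the claim.

Let $I_R=\{|t-t_0|\le\delta+C_2^2R^2\}$. Let $\mathcal N(R)$ be the maximal number of $R$-separated points of $\{\rho\le R\}$ with times in $I_R$, and put
$$D(R)=\int_{I_R}\int_{\{0<\rho\le R\}}\rho^{-2}d\omega_t\,dt.$$
By (i) and Lemma 4.1(c), and then by (ii),
$$D(R)\le C\mathcal N(R)R^n\le C'\big(D(4R)-D(R)\big).$$
Thus $D(R)\le\frac{C'}{1+C'}D(4R)$. Iteration gives $D(R)\le CR^\gamma$ for some $\gamma>0$, and then $\mathcal N(R)\le CR^{\gamma-n}$. Each $Q_R$ has volume $CR^{n+3}$, and the second bound follows. ∎

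Set $\beta=1+\gamma/4$ and $R_j=2^{-j}\rho_*$. Since $\|w(R,\cdot)\|_{L^2}\le CR^{2+\gamma/2}$, we have
$$N(t):=1+\sum_{j\ge0}R_j^{-1-\beta}w(2R_j,t)\in L^2(t_0-\delta,t_0+\delta).\tag{6.2}$$

## 7. Weak-strong uniqueness: Proof of Theorem 3.7

### 7.1. The linearized inequality

Let $Z$ be a subflow with forcing $\tilde\lambda$, and let $\Lambda$ be a primitive of $\tilde\lambda-\lambda$. Near a regular point of $\mathcal F$, (3.2) gives
$$\partial_tS-\Delta s=as,\qquad a=\sum_i\frac{k_i^2}{1+sk_i},$$
where $k_i$ are the principal curvatures at $\pi(x,t)$.

Let $\zeta$ be smooth, let $\delta>0$ be small, and let $G'=C_0(|\Lambda|+\delta|\tilde\lambda|)$ with $C_0\ge\sup(a+|\nabla\zeta|)$. Suppose that
$$\frac{s-\Lambda}\delta-\zeta-\frac G\delta$$
has a local maximum on $Z$, relative to earlier times, at some point. We claim that at this point
$$\partial_t\zeta-(I-\nabla s\otimes\nabla s):\nabla^2\zeta\le a\,\frac{s-\Lambda}\delta+O(\delta).\tag{7.1}$$
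Indeed, apply (V1) with
$$\varphi=S-\delta\zeta-C_0\int|\Lambda|,\qquad g=-L-\Lambda-C_0\delta\int|\tilde\lambda|.$$
Since $\nabla^2s\,\nabla s=0$, we have $\Delta^\top\varphi=\Delta s-\delta(I-\nabla s\otimes\nabla s):\nabla^2\zeta+O(\delta^2)$. Together with $as-C_0|\Lambda|\le a(s-\Lambda)$, this gives (7.1).

If $\zeta$ is constant along the normals of a smooth mean curvature flow, the left side of (7.1) is the heat operator of that flow.

An *unforced subflow* is a closed set satisfying (V0), and (V1) with $\tilde\lambda=g=0$. Suppose that subflows $Z_k$ have a common constant in (V0) and that their forcings tend to zero in $L^1_{loc}$. Then any local Hausdorff limit is an unforced subflow, as one sees by taking $g_k=-C\int|\tilde\lambda_k|$ at a strict maximum.

We need the following *contact principle*. Let an unforced subflow lie in $\{s\le0\}$, where $s$ belongs to a smooth connected mean curvature flow. Letting $\delta\to0$ in (7.1), with $\Lambda=0$, shows that the indicator function of the contact set is a viscosity subsolution of the heat equation on that flow. By the strong maximum principle, contact at one point implies that the subflow contains all earlier points of the flow.

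### 7.2. Two vanishing theorems

**Lemma 7.1.** *Let $\beta>1$ and consider a model flow in $\mathfrak M$.*

- (a) *Suppose the flow is smooth and nonempty for $t\le0$. Let $z$ be an upper semicontinuous viscosity subsolution of $\partial_tz=\Delta z+|A|^2z$ for $t\le0$, with $0\le z\le\rho^{-\beta}$. Then $z=0$.*
- (b) *Let $Z$ be an unforced subflow on $(-\infty,0]$ on which $\rho^\beta\min\{\rho,s\}$ is bounded above. Then $Z\subset K^+$.*

*Proof.* (a) The mean curvature $H>0$ solves the same equation. So $y=z/H$ is a subsolution of $\partial_ty=\Delta y+2\nabla\log H\cdot\nabla y$. By (6.1), $y\le CH^{\beta-1}$, and hence $y^*=\sup y$ is finite.

Suppose $y^*>0$. Along a maximizing sequence, $H$ is bounded above and below. Translate these points to the origin, pass to a limit in $\mathfrak M$, and take the upper relaxed limit of $y$ for $t\le0$. We obtain a subsolution on a model flow which attains its maximum $y^*$ and still satisfies $y\le CH^{\beta-1}$. By the strong maximum principle it equals $y^*$ at all earlier times. This contradicts $\inf H=0$.

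(b) Let $y=\pm(t-U(x))$, with the sign chosen so that $K^+=\{y\le0\}$. By (6.1),
$$y\le C\min\{\rho^2,\rho^{1-\beta}\}\quad\text{on }Z.\tag{7.2}$$
Suppose $y^*=\sup_Zy>0$. Along a maximizing sequence, $\rho$ is bounded above and below. After translating and passing to a limit, we may assume that $y^*$ is attained at $0\in Z$, and (7.2) persists.

Thus $Z$ lies on one side of the time translate $\mathcal M'=\{y=y^*\}$ and touches it at $0$. If it touches $\mathcal M'$ at any regular point, it contains the past of $\mathcal M'$. There $\rho$ is unbounded, which contradicts (7.2).

So $0$ is a singular point of $\mathcal M'$, and the flow is the product of a compact flow with $\mathbb R^l$. Replace $Z$ by the closure of the union of its translates along $\mathbb R^l$. This is again an unforced subflow satisfying (7.2) and $y\le y^*$, so it touches $\mathcal M'$ at no regular point. By compactness of the cross-section, $Z_{-1}$ has positive distance from $M'_{-1}$.

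Let $Y$ be a regular point of $\mathcal M'$ close to $0$. The flow $\mathcal M'-Y$ is smooth on $[-1,0]$ and passes through $0\in Z$. At time $-1$, the set $Z$ lies strictly on one side of it. By (V0), $Z$ still lies on that side at the first time of contact. This contradicts the contact principle. ∎

### 7.3. The weighted stability estimate

Let $t_0$ be tame. Let $Z$ be a subflow with forcing $\tilde\lambda$, defined for times near $t_0$. Assume that $Z\subset K^+$ and $\tilde\lambda=\lambda$ for $t\le t_0$, and set
$$\Lambda(t)=\int_{t_0}^t(\tilde\lambda-\lambda),\qquad\sigma(t)=\|\Lambda\|_{L^2(t_0,t)}.$$

**Proposition 7.2.** *For $t>t_0$ close to $t_0$,*
$$\mathcal E(t):=\sup_{Z\cap\{\tau\le t\}}\rho^\beta\min\{\rho,(s-\Lambda)_+\}\le\sigma(t).\tag{7.3}$$

*Proof.* Otherwise there are $t_k\downarrow t_0$ with $\mathcal E_k:=\mathcal E(t_k)>\sigma(t_k)$. Choose points $X_k\in Z$, with times in $(t_0,t_k]$, at which the quantity in (7.3) is at least $\mathcal E_k/2$. Let $R_k=\rho(X_k)>0$. After passing to a subsequence, one of three cases occurs.

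*Case 1: $R_k\ge c>0$.* The points $X_k$ converge to some $(x_0,t_0)\in K^+$ with $\rho>0$. Since $s>\Lambda$ at $X_k$, this is a regular point of $\mathcal M$, and $\mathcal E_k\to0$. Put $\delta=\mathcal E_k$. For a small fixed $r$ we have $(s-\Lambda)/\delta\le C_3$ on $Z\cap(\overline{B_r(x_0)}\times[t_0,t_k])$. Take
$$\zeta=2C_3r^{-2}\big(|x-x_0|^2+C_4(t-t_0)\big),\qquad G(t_0)=0.$$
On this part of $Z$, the function $(s-\Lambda-G)/\delta-\zeta$ is nonpositive on the parabolic boundary. For large $C_4$, (7.1) excludes a positive maximum elsewhere. Hence
$$\frac12\le\frac{(s-\Lambda)(X_k)}\delta\le\zeta(X_k)+C_0\sqrt{t_k-t_0}+C_0\int_{t_0}^{t_k}|\tilde\lambda|\to0,$$
a contradiction.

In the other two cases $R_k\to0$. We rescale both flows at $(X_k,R_k)$ and put $\delta_k=\mathcal E_kR_k^{-1-\beta}\le2$. The reference flows converge to a model flow in $\mathfrak M$ with $\rho(0)=1$. In the new variables,
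$$\rho_k^\beta\min\{\rho_k,s_k-\Lambda_k\}\le\delta_k\ \text{ on }Z_k\cap\{t\le0\},\qquad(s_k-\Lambda_k)(0)\ge\delta_k/2.\tag{7.4}$$
Both forcings tend to zero in $L^2_{loc}$. Since $\beta>1$, we have on $\{t\le0\}$
$$\|\Lambda_k\|_{L^2}\le R_k^{-2}\mathcal E_k=R_k^{\beta-1}\delta_k=o(\delta_k),\qquad\|\Lambda_k\|_{L^\infty}^2\le2\|\Lambda_k\|_{L^2}\|\Lambda_k'\|_{L^2}\to0.\tag{7.5}$$

*Case 2: $R_k\to0$ and $\delta_k\ge c>0$.* The sets $Z_k\cap\{t\le0\}$ converge to an unforced subflow containing $0$. By (7.4) and (7.5), it satisfies the hypothesis of Lemma 7.1(b). The interfaces converge in $C^2$ in $Q_1$, so (7.4) also gives $0\notin K^+$. This is a contradiction.

*Case 3: $R_k\to0$ and $\delta_k\to0$.* Now $s_k(0)\to0$. So $0$ is a regular point of the model flow, which is therefore smooth for $t\le0$. On this flow define
$$z(X)=\limsup_{k\to\infty,\;X'\to X}\ \mathbf 1_{Z_k\cap\{t\le0\}}(X')\,\frac{(s_k-\Lambda_k)_+(X')}{\delta_k}.$$
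By (7.4), $0\le z\le\rho^{-\beta}$ and $z(0)\ge\frac12$.

Let $z-\zeta$ have a strict local maximum at a point where $z>0$, and extend $\zeta$ constantly along normals. By (7.5), the functions $G_k/\delta_k$ of Section 7.1, normalized by $G_k(0)=0$, tend to zero locally uniformly. So, along a subsequence, $(s_k-\Lambda_k-G_k)/\delta_k-\zeta$ has local maxima on $Z_k\cap\{t\le0\}$ whose positions and values converge to those for $z-\zeta$. By Corollary 5.3, (7.1) passes to the limit and gives
$$\partial_t\zeta\le\Delta\zeta+|A|^2z.$$
Where $z=0$ this inequality is automatic. Lemma 7.1(a) yields $z=0$, a contradiction. ∎

### 7.4. The volume constraint

**Proposition 7.3.** *Let $t_0$ be tame. Let $Z^\pm$ be subflows near $t_0$, with forcings $\pm\tilde\lambda$, which satisfy the volume bounds in (3.3). If $Z^\pm\subset K^\pm$ and $\tilde\lambda=\lambda$ up to time $t_0$, then the same holds up to some later time.*

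*Proof.* Let $Z=Z^+$, fix $t>t_0$ close to $t_0$, and write $\sigma=\sigma(t)$. We first show that
$$|Z_t\setminus K_t^+|\le C\sigma N(t).\tag{7.6}$$
Let $R=R_j$ and $h=\sigma(R/2)^{-\beta}$, and consider the part of $Z_t\setminus K_t^+$ in the shell $\{R/2<\rho\le R\}$.

If $h\ge R/8$, its volume is at most $8hR^{-1}w(R,t)$. If $h<R/8$, then $0<s\le h$ on it by (7.3). The shell is covered by at most $CR^{-d}w(2R,t)$ balls of radius $R/8$ centered in it. In the concentric balls of radius $R/2$, the interface is regular, with $|A|\le2/R$ and area at most $CR^n$. So each ball contributes volume at most $ChR^n$.

In both cases the volume is at most $C\sigma R^{-1-\beta}w(2R,t)$. Summing over $j$ gives (7.6).

Next, fix a regular point at time $t_0$, which exists by Lemma 6.1. Near it, (7.3) gives $Z_t\subset\{s\le\Lambda(t)+C\sigma\}$. Hence
$$|K_t^+\setminus Z_t|\ge c\,(-\Lambda(t)-C\sigma).$$
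By Proposition 6.4, $|M_t|=0$, and so $|Z_t|\ge|\mathscr A_0|=|K_t^+|$. Combining these facts with (7.6) gives $-\Lambda(t)\le CN(t)\sigma(t)$.

The same argument applies to $Z^-$ and the flow $(\omega,1-\chi,-\lambda)$. Therefore
$$|\Lambda(t)|\le CN(t)\sigma(t),\qquad\text{that is,}\qquad(\sigma^2)'\le C^2N^2\sigma^2.$$
By (6.2) and Gronwall's lemma, $\sigma=0$ near $t_0$. Thus $\tilde\lambda=\lambda$, and (7.3) gives $Z^\pm\subset K^\pm$. ∎

Propositions 7.2 and 7.3 also hold at $t_0=0$ if the reference flow is the classical solution of [ES]. In that case we take $\rho\equiv\rho_*$ small, so that $N$ is constant and only Case 1 occurs.

### 7.5. Conclusion of the proof

Consider any Brakke solution. By Lemma 6.1 we may take $\kappa$ continuous at $0$. Since $\partial\mathscr A_0$ is smooth, $\sup_x\int\Phi_{(x,t)}d\omega_0\to1$ as $t\to0$. Lemma 4.1(a) and Theorem 3.4, applied at scale $\sqrt t/2$, show that all points with small $t>0$ are regular. Thus $T_{\rm tame}>0$. The set of tame times is open by Lemma 6.3.

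We prove assertion 1. The identity $\omega_t=|\nabla\chi_t|$ is Lemma 6.1. Lemma 4.1(b) gives $M_0=\partial\mathscr A_0$. It also gives (V0) for $K^\pm$, because the phase at a fixed $x$ can change only when $\mathcal M$ passes through $x$. At regular points, (V1) follows from Lemma 5.1. Off $\mathcal M$ it is vacuous.

It is vacuous at singular points too. A test function there satisfies $g(t)-g(t_0)\ge-o(\sqrt{t_0-t})$ for $t<t_0$. The tangent flow would then lie in a half-space bounded by a hyperplane through the origin, which is false for a cylinder. This proves assertion 1.

Now let a viscosity solution, or a second Brakke solution, be given. In the second case let $Z^\pm$ be its sets $\tilde K^\pm$. Comparing both solutions with the classical one, we find $Z^\pm\subset K^\pm$ and $\tilde\lambda=\lambda$ for a short time. Let $t_0$ be the supremum of the times up to which this holds, and suppose that $t_0<T_{\rm tame}$ and that the competitor is defined beyond $t_0$. By (V0), the inclusions hold at time $t_0$ as well.

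In the Brakke case, the inclusions give $\tilde\chi=\chi$, because $|M_t|=0$. Assertion 1 then gives $\tilde\omega=\omega$ as long as both flows are tame. Since tameness depends only on the past, the second flow is tame up to and including $t_0$, and hence slightly beyond. So $\tilde K^\pm$ are subflows near $t_0$.

In both cases Proposition 7.3 contradicts the definition of $t_0$. This proves assertion 2 and, together with the volume bounds, assertion 3. ∎

**Remark 7.4.** The theorem also holds if the volume conditions are replaced by $\lambda=\tilde\lambda=0$. Proposition 7.2 with $\Lambda=0$ then replaces Proposition 7.3.

## 8. Proof of Theorem 3.9 and Proposition 3.10

We add to the interface a small diffuse varifold which cancels part of its mean curvature. This lowers the dissipation in (3.4) by more than the added mass. The resulting surplus can then be spent on halting the flow.

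### 8.1. Points of high curvature after the neckpinch

We claim that, for each $\eta>0$ and all small $h>0$, there is $x'\in M_{T+h}$ with
$$\rho(x',T+h)\le\eta\sqrt h.\tag{8.1}$$
Fix $\Gamma>2/\eta$. At a singular point of $M_T$, the tangent flows are empty for positive times, so $\operatorname{dist}(\cdot,M_{T+h})/\sqrt h\to\infty$. At a regular point this ratio tends to zero. By connectedness there is $x\in M_T$ with $\operatorname{dist}(x,M_{T+h})=\Gamma\sqrt h$. Let $x'$ be a nearest point of $M_{T+h}$.

If (8.1) fails along a sequence $h\to0$, rescale at $(x',T+h)$ by $\sqrt h$. The limit is regular at the origin, and some point of $M_{-1}$ has distance $\Gamma$ from $M_0$, attained at the origin. So the limit is a model flow, and its support function in the normal direction at the origin decreases by at least $\Gamma$ during $[-1,0]$. By concavity, $H(0)\ge\Gamma$. Hence $\rho(0)\le\sqrt2/\Gamma<\eta$, a contradiction.

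### 8.2. Lowering the dissipation

Let $P=I-e_3\otimes e_3$ and $\varpi=\frac12(\delta_{e_3}+\delta_{-e_3})$. Take $t_0=T$ in the definition of $\mathfrak M$. The flows in $\mathfrak M$ with $0\in\mathcal M$ and $\rho(0)\le1$ form a compact set of model flows. So there are $c_1,R_1>0$ such that all of them satisfy
$$\int_{M_t\cap B_{R_1}}|\mathbf H||P\nu|^2d\mathcal H^2\ge3c_1\quad\text{for }t\in[-2,-1].$$
Since discs have zero capacity in the plane, there is $f\in C_c^\infty(\mathbb R^3;[0,1])$ with $f=1$ on $B_{R_1+1}$ and $2\int|P\nabla f|^2\le c_1$.

For $R=\eta\sqrt h$ and $x'$ as in (8.1), put $f_R=f((\cdot-x')/R)$. Let $t\in[T+h-2R^2,T+h-R^2]$. If $h$ is small, then $M_t$ is regular on $\operatorname{supp}f_R$ and $C^2$-close there to a rescaled model flow. Assume that $\chi=1$ on the convex side; the other case is symmetric. For $\alpha>0$, replace $\mu_t$ by
$$\mu_t+\alpha f_R^2(1-\chi_t)\,\mathcal L^3\otimes\varpi.$$
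On the added part we set $V=0$, and $\mathbf m=0$ there. So the compatibility condition and the transport equation are unchanged.

Integration by parts shows that the new mean curvature is $2P\nabla f_R/f_R$ on the added part and $\mathbf H-\alpha f_R^2P\mathbf n$ on $M_t$. Therefore $\frac12\int|\mathbf H-\lambda\mathbf m|^2$ changes by
$$-\alpha\int_{M_t}(|\mathbf H|-\lambda)f_R^2|P\nu|^2+\frac{\alpha^2}2\int_{M_t}f_R^4|P\nu|^2+2\alpha\int(1-\chi_t)|P\nabla f_R|^2.$$
This is at most $-c_1\alpha R+C|\lambda|\alpha R^2+C\alpha^2R^2$.

The added mass $m$ is comparable to $\alpha R^3$. By Young's inequality there are $c_2,C_5>0$, independent of $\eta$ and $h$, such that the change is at most
$$(-c_2R^{-2}+C_5\lambda^2)\,m\qquad\text{whenever }m\le c_2R^2.\tag{8.2}$$

### 8.3. Proof of Theorem 3.9

Fix $\eta$ so small that $c_2R^{-2}\ge2/(t-T)$ for the times $t$ considered above. For $h=(1-\eta^2)^j$, $j$ large, the corresponding time intervals cover a right neighborhood of $T$. At each such time we add the mass
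$$m(t)=(t-T)^2\exp\Big(-C_5\int_T^t\lambda^2\Big).$$
For $t$ close to $T$ it satisfies $m\le c_2R^2$. By (8.2), the change of the dissipation is at most $-m'(t)$. Since $m(T)=0$, the modified flow satisfies (3.4) up to some time $t_1\in(T,T+\delta)$. We choose $t_1$ outside the exceptional null set, with $\int|\mathbf H|^2d\omega_{t_1}<\infty$.

On $(t_1,t_1+\ell)$ we keep $\chi=\chi_{t_1}$, set $V=\lambda=0$, and take the varifold
$$\mu_{t_1}+m(t)\,|\Omega|^{-1}\mathcal L^3\otimes\varpi,\qquad m'(t)=-\frac12\int|\mathbf H|^2d\omega_{t_1}.$$
The added part is stationary on the torus. So (3.4) continues to hold, provided $\ell$ is small enough that $m$ stays positive. At time $t_1+\ell$ we discard the added part and resume the original flow with delay $\ell$.

The original phase is not constant on any time interval just after $T$. Otherwise we would have $\mathbf H=\lambda\mathbf n$ at all regular points. But $|\mathbf H|$ is bounded near a fixed regular point of $M_T$, and it is of order $1/R$ somewhere on $\operatorname{supp}f_R$. Hence different small values of $\ell$ give different phases. ∎

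The construction does not use the volume constraint. With $\lambda=0$ it applies equally to the solutions of [HL].

### 8.4. Proof of Proposition 3.10

Let $E\subset\mathbb R^3$ be a smooth mean convex dumbbell whose level set flow disconnects; see [An]. By [W1], this flow has multiplicity one and only cylindrical singularities. It is smooth and disconnected at some time $t_*$. Fix a ball $B\subset\Omega$ and a point $x_0\notin\overline B$. Let $\mathcal F_k$ be given by Theorem 3.3 for
$$\mathscr A_0^k=B\cup(x_0+r_kE),\qquad r_k\to0.$$

We first show that $\kappa_k(\tau r_k^2)\to0$ for each fixed $\tau$, using the notation of Appendix A. Choose a smooth field $\xi$ with $\int_B\operatorname{div}\xi=1$. Multiplying (A.1) by $\xi\cdot\nabla u_\varepsilon$ gives
$$|\lambda_\varepsilon|\,\Big|\int\psi_\varepsilon\operatorname{div}\xi\Big|\le C\Big(1+\int\varepsilon(\partial_tu_\varepsilon)^2\Big)^{1/2}.$$
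For small times, $\psi_\varepsilon$ is close to $\chi_B$ in $L^1$. The energy inequality then gives
$$\kappa_k(t)\le C\big(t+|\nabla\chi^k_0|(\Omega)-|\nabla\chi^k_t|(\Omega)\big).$$
At $t=\tau r_k^2$ the right side tends to zero, by lower semicontinuity of the perimeter.

The rescalings of $\mathcal F_k$ at $((x_0,0),r_k)$ thus converge to an unforced flow starting from $E$. By Remark 7.4, this is the level set flow. For large $k$, all times up to $t_*r_k^2$ are tame. Near $\partial B$ and near the initial time this follows from Theorem 3.4. Elsewhere it follows from Proposition 6.2 and isolation, as in Lemma 6.3.

At time $t_*r_k^2$, the interface near $x_0$ is disconnected. So there is a first singular time $T<t_*r_k^2$. Before $T$, the flow is regular and $\lambda$ is given by (1.1), so it is classical by parabolic regularity.

The part of $M_T$ near $x_0$ is connected, being a Hausdorff limit of connected surfaces by Lemma 4.1(b). It bounds a set of positive volume, so it contains regular points by Lemma 6.1. It also contains a singular point. ∎

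## Appendix A. Proof of Theorem 3.3

Let $W(u)=18u^2(1-u)^2$. The equation of [Ta] is
$$\varepsilon\partial_tu_\varepsilon=-f_\varepsilon+\lambda_\varepsilon\sqrt{2W(u_\varepsilon)},\qquad f_\varepsilon=-\varepsilon\Delta u_\varepsilon+\varepsilon^{-1}W'(u_\varepsilon),\tag{A.1}$$
where $\psi_\varepsilon=\int_0^{u_\varepsilon}\sqrt{2W}$ and $\lambda_\varepsilon(t)=\varepsilon^{-\alpha}\int(\psi_\varepsilon(0)-\psi_\varepsilon(t))\,dx$ for a fixed $\alpha\in(0,1)$. Let $e_\varepsilon=\frac\varepsilon2|\nabla u_\varepsilon|^2+\frac1\varepsilon W(u_\varepsilon)$.

By [Ta] and [Po, Section 4], the following holds along a subsequence, locally in time.

- We have $0\le u_\varepsilon\le1$. The discrepancy $\frac\varepsilon2|\nabla u_\varepsilon|^2-\frac1\varepsilon W$ is nonpositive and tends to zero in $L^1$.
- $\lambda_\varepsilon\rightharpoonup\lambda$ in $L^2$, and $\iint f_\varepsilon^2/\varepsilon$ is bounded.
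- The functions $\psi_\varepsilon$ are bounded in $C^{1/2}_tL^1_x$ and converge to a phase $\chi$ of constant volume.
- For $t=0$ and a.e. $t>0$, $e_\varepsilon\,dx\to\omega_t$. These measures are integral, dominate $|\nabla\chi_t|$, have nonincreasing mass, and $\omega_0=|\nabla\chi_0|$.
- $f_\varepsilon\nabla u_\varepsilon=\operatorname{div}(e_\varepsilon I-\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon)$ converges weakly to $\mathbf H\,\omega_t\,dt$, with $\mathbf H\in L^2$.

It remains to prove (3.1) and parity.

**The local energy inequality.** From (A.1),
$$\frac d{dt}\int\phi e_\varepsilon=\int-\frac\phi\varepsilon\Big(f_\varepsilon-\frac{\lambda_\varepsilon}2\sqrt{2W}\Big)^2+\frac{\lambda_\varepsilon^2W}{2\varepsilon}\phi+\nabla\phi\cdot(f_\varepsilon\nabla u_\varepsilon-\lambda_\varepsilon\nabla\psi_\varepsilon)+e_\varepsilon\partial_t\phi.$$
The second term is absorbed by the factor $e^{-\kappa_\varepsilon}$, where $\kappa_\varepsilon=\frac12\int_0^t\lambda_\varepsilon^2$. By Helly's theorem we may assume $\kappa_\varepsilon\to\kappa$ pointwise, and $\kappa-\frac14\int_0^t\lambda^2$ is nondecreasing. For every smooth field $\xi$,
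$$\frac1\varepsilon\Big(f_\varepsilon-\frac{\lambda_\varepsilon}2\sqrt{2W}\Big)^2\ge2\xi\cdot\Big(f_\varepsilon\nabla u_\varepsilon-\frac{\lambda_\varepsilon}2\nabla\psi_\varepsilon\Big)-|\xi|^2e_\varepsilon.$$
Also $\lambda_\varepsilon\nabla\psi_\varepsilon\rightharpoonup\lambda\nabla\chi$, because $\psi_\varepsilon$ converges strongly. Passing to the limit and optimizing over $\xi$ gives (3.1) for a.e. $t_2$ and a.e. $t_1$, including $t_1=0$. Taking left-continuous representatives of $\omega$ and $\kappa$ gives it for all times.

**Parity.** We use a slicing argument in the spirit of [HT]. For a.e. $t$, Fatou's lemma gives a subsequence along which $\int f_\varepsilon^2/\varepsilon$ is bounded and the discrepancy tends to zero in $L^1$.

At $\omega_t$-a.e. point we blow up along a diagonal sequence. This gives functions $u$ on $B_2^n\times(-2,2)$, with $\varepsilon\to0$, such that
$$e_\varepsilon\,dx\to\theta\,\mathcal H^n\llcorner\{x_d=0\},\qquad\int f_\varepsilon^2/\varepsilon\to0,$$
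and the discrepancy vanishes in $L^1$. Here $\theta$ is the multiplicity. The limit of $u$ jumps across $\{x_d=0\}$ exactly if the point lies in the reduced boundary.

Testing the stress identity with $x_d\phi\,e_d$ shows that $\varepsilon|\nabla'u|^2\to0$ in $L^1_{loc}$. Now integrate its horizontal components in $x_d$, against a cutoff $\zeta(x_d)$ equal to one on $[-1,1]$. The function $g=\int\zeta e_\varepsilon\,dx_d$ then satisfies $\nabla'g=\operatorname{div}'F_1+F_2$ with $F_1,F_2\to0$ in $L^1_{loc}$. By Allard's strong constancy lemma [Al], nonnegative functions with this property and bounded integrals converge in $L^1_{loc}$ to a constant. Hence $g\to\theta$.

Fix a small $\delta>0$. Let $b(u)$ equal $u$ on $[0,\delta]$, equal $u-1$ on $[1-\delta,1]$, and be affine in between. Then $W'b\ge0$ and $b'\ge-C\delta$. Testing $f_\varepsilon$ with $\phi\,b(u)$ shows that the local energy of $\{u\notin[\delta,1-\delta]\}$ is at most $C\delta+o(1)$. Moreover, $\varepsilon^3|\nabla^2u|^2$ is bounded in $L^1_{loc}$, since $(W')^2\le CW$.

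By Chebyshev's inequality we can choose vertical segments $\{x'\}\times[-1,1]$ on which the energy tends to $\theta$ and the one-dimensional versions of all these bounds and convergences hold. On them, $u$ is bounded in $C^{1,1/2}$ at scale $\varepsilon$. Therefore $\varepsilon|\partial_du|-\sqrt{2W}\to0$ uniformly on $\{\delta\le u\le1-\delta\}$.

So $u$ crosses $[\delta,1-\delta]$ monotonically some number $J$ of times, and each crossing carries energy $1+O(\delta)+o(1)$. For small $\delta$ this forces $J=\theta$. Finally, $J$ is odd exactly if the limit of $u$ jumps. ∎
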